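\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremZ}{Theorem Z}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\E{\mathbf{E}}
\def\eps{\varepsilon}
\def\PP{\mathscr{P}}

\begin{document}

\title[Cubes with shifted prime differences]{On S\'ark\"ozy's theorem for cubes with shifted prime differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $k \geq 1$. If $A \subset \{1,\dots,N\}$ contains no $k$-dimensional Hilbert cube in which every two vertices differ by a prime minus one, then $|A| \ll_k N^{1-c_k}$ for some $c_k>0$. The proof uses the recently announced zero-free half-plane for Dirichlet $L$-functions.
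\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

\section{Introduction}

Write $\PP_k$ for the set of $h \in \Z^k$ such that $|v \cdot h| + 1$ is prime for every nonzero $v \in \{-1,0,1\}^k$. A \emph{shifted prime cube} of dimension $k$ is a set
\[ \{ x + \omega \cdot h : \omega \in \{0,1\}^k \}, \qquad x \in \Z,\ h \in \PP_k. \]
It has $2^k$ elements, and any two of them differ by a number $p-1$ with $p$ prime. Let $\delta_k(N)$ be the maximum of $|A|/N$ over the sets $A \subset \{1,\dots,N\}$ which contain no such cube.

For $k=1$ this is S\'ark\"ozy's problem. He proved in \cite{sarkozy} that $\delta_1(N) \to 0$. The bounds of Ruzsa and Sanders \cite{rs} and of Wang \cite{wang} have the shape $\exp(-(\log N)^c)$, and Green \cite{green} obtained the power saving $\delta_1(N) \ll N^{-c}$. Power savings have since been announced for other two-point patterns, notably square differences \cite{oai-squares} and polynomial differences at prime arguments \cite{oai-primes}.

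Much less is known about patterns with more than two points. Qualitative multiple recurrence along the shifted primes is due to Frantzikinakis, Host and Kra \cite{fhk} and to Wooley and Ziegler \cite{wz}. Bergelson, Leibman and Ziegler \cite{blz} derived results of this kind from the presence of finite IP-sets in the shifted primes, a consequence of the work of Green, Tao and Ziegler \cite{gt,gtz} on linear equations in primes. That work also gives $\delta_k(N) \to 0$ for every $k$. On the quantitative side, Tao and Ter\"av\"ainen \cite{tt} and Krause, Mousavi, Tao and Ter\"av\"ainen \cite{kmtt} treat progressions with shifted prime difference, saving at most a power of $\log N$. The strongest Gowers uniformity estimates for the primes that we know of in the literature \cite{leng,mtw} rest on the inverse theorem of Leng, Sah and Sawhney \cite{lss}. They save $\exp(-(\log N)^c)$, which is not enough to handle sets of size $N^{1-c}$.

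We prove a power saving in every dimension.

\begin{theorem}\label{main}
For every $k \geq 1$ there is $c_k > 0$ such that $\delta_k(N) \ll_k N^{-c_k}$.
\end{theorem}

The conclusion requires $\frac12(3^k-1)$ linear forms in $k$ variables to be simultaneously prime. The complexity of this system tends to infinity with $k$, so the circle method alone does not suffice. By passing to subsets of a larger cube, one also finds in any set of size $N^{1-c}$ a sumset $B_1 + \dots + B_k$ with $|B_i| = t$, whose $t^k$ elements are distinct and differ pairwise by shifted primes. Here $c>0$ depends on $k$ and $t$, and $N$ is large.

Green's theorem comes from a quantitative form of the van der Corput property of Kamae and Mend\`es France \cite{kmf}, which is a statement about positive definite functions on $\Z$. Theorem \ref{main} comes from its analogue of order $k$. Let
\[ K_N(h) := N^{-1}\max(1 - |h|/N, 0). \]
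We write $X \lessapprox Y$, or $Y \gtrapprox X$, if $|X| \ll_\eps N^{\eps} Y$ for every $\eps > 0$.

\begin{theorem}\label{vdc}
For every $k \geq 1$ there is $c > 0$ such that the following holds whenever $N$ is a sufficiently large power of two. Let $\Gamma : \Z^k \to \C$ be bounded by $1$ and positive definite in each variable separately. Suppose that
\[ \gamma := \sum_{h \in \Z^k} K_N(h_1) \cdots K_N(h_k) \Gamma(h) \geq N^{-c}. \]
Then $|\Gamma(h)| \gtrapprox \gamma$ for $\gtrapprox \gamma^{2^k-1} N^k$ elements $h$ of $\PP_k \cap (-N,N)^k$.
\end{theorem}

One consequence is a version of the cubic recurrence theorem (see \cite{hk}) along the shifted primes, with polynomially bounded return times.

\begin{corollary}\label{ergodic}
For every $k \geq 1$ there is $C_k$ with the following property. Let $T_1,\dots,T_k$ be commuting invertible measure-preserving maps of a probability space $(X,\nu)$, and let $\nu(E) = \alpha > 0$. Then there is $h \in \PP_k$ with $\max_i |h_i| \ll_k \alpha^{-C_k}$ such that, for every $\eps>0$,
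\[ \nu\Big( \bigcap_{\omega \in \{0,1\}^k} T_1^{-\omega_1 h_1} \cdots T_k^{-\omega_k h_k} E \Big) \gg_{k,\eps} \alpha^{2^k + \eps}. \]
\end{corollary}

Bernoulli shifts show that the exponent $2^k$ cannot be reduced.

Our information about zeros of $L$-functions is the following theorem of OpenAI \cite{oai-zeros}, on which \cite{oai-primes} also depends.

\begin{theoremZ}
There is an absolute constant $\sigma_0 > 0$ such that no Dirichlet $L$-function, $\zeta$ included, has a zero with $\Re s \geq 1 - \sigma_0$.
\end{theoremZ}

At present this is available as a preprint. We use it only through the two exponential sum estimates \eqref{mu-fourier} and \eqref{lam-fourier}, and a reader who prefers to may regard it as a hypothesis, far weaker than GRH.

We should say what is not achieved. The constants $c_k$ are extremely small, whereas the usual random construction of sets without cubes shows only that $c_k \leq k/(2^k-1)$. We make no progress towards the expected bound $\delta_1(N) = N^{-1+o(1)}$. Nor do we treat arithmetic progressions with shifted prime difference. Their counting function is not positive definite, and Behrend's construction rules out a power saving for them.

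\emph{Notation.} We write $[N] = \{1,\dots,N\}$ and $e(\theta) = e^{2\pi i \theta}$, and $\Vert \theta \Vert$ is the distance from $\theta$ to $\Z$. A function is $1$-bounded if its modulus is at most $1$. For $u \in \Z^r$ we put $\Sigma u = u_1 + \dots + u_r$. If $f$ is finitely supported, then $\widehat f(\theta) = \sum_n f(n) e(n\theta)$. If $G$ is periodic, then $G^\wedge$ is defined by $G(n) = \sum_{\xi \in \Q/\Z} G^\wedge(\xi) e(\xi n)$. The Ramanujan sum is $c_q(n)$, Dirichlet convolution is $*$, and $\Lambda'$ is the von Mangoldt function with the proper prime powers removed.

For $h \in \Z$ put $\Delta_h f(x) = f(x+h)\overline{f(x)}$, and for $h \in \Z^s$ put $\Delta_h = \Delta_{h_1} \cdots \Delta_{h_s}$. The Gowers norms are normalised by
\[ \Vert f \Vert_{U^s[N]}^{2^s} := N^{-s-1} \sum_{x \in \Z} \sum_{h \in \Z^s} \Delta_h (f 1_{[N]})(x). \]
The standard facts about them that we need are listed in Appendix \ref{app}. Implied constants may depend on dimensions, orders of Gowers norms and fixed exponents.

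\section{Weights on prime constellations}

The cube will be built one edge at a time. Given $g \in \PP_j$, the possible next edges are the $h$ with $(g,h) \in \PP_{j+1}$, and these correspond to prime constellations of size $3^j$. For any one $g$ with $j \geq 1$, such constellations are out of reach. The next theorem says that for almost every $g$ they nevertheless have the van der Corput property, with a power saving both in that property and in the number of exceptions. We let $\PP_0$ consist of the empty tuple.

\begin{theorem}\label{weight}
For every $j \geq 0$ there is $\rho = \rho_j > 0$ such that, for large $N$, there is a set $\mathscr{E} \subset \Z^j$ of size at most $N^{j-\rho}$ with the following property. Let $g \in \PP_j \cap (-N,N)^j$ lie outside $\mathscr{E}$. Let $H$ be an integer with $N^{1-\rho} \leq H \leq N$, and suppose that $|v \cdot g| \geq H$ for all nonzero $v \in \{-1,0,1\}^j$. Then there is an even function $\Psi : \Z \to \R$ such that
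\begin{enumerate}
\item $\Psi(h) = 0$ unless $|h| < H$ and $(g,h) \in \PP_{j+1}$;
\item $\Psi(h) \lessapprox H^{-1}$ for all $h$;
\item $\widehat\Psi(\theta) \geq \widehat{K_H}(\theta) - N^{-\rho}$ for all $\theta$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{vdc}]
Take $c = 2^{-k} \min_{j < k} \rho_j$. For $0 \leq j \leq k$ set
\[ \Gamma_j(h_1,\dots,h_j) := \sum_{h_{j+1},\dots,h_k} K_N(h_{j+1}) \cdots K_N(h_k) \Gamma(h), \]
so that $\Gamma_0 = \gamma$, $\Gamma_k = \Gamma$ and $|\Gamma_j| \leq 1$. We show by induction on $j$ that there is a set $\mathscr{G}_j \subset \PP_j \cap (-N,N)^j$ of size $\gtrapprox \gamma^{2^j-1} N^j$ on which $|\Gamma_j| \gtrapprox \gamma$. This is clear when $j = 0$, and the case $j = k$ is the theorem.

Suppose that $j < k$ and that $\mathscr{G}_j$ has been found. Write $|\mathscr{G}_j| = \eta (2N)^j$ and $\rho=\rho_j$, and let $H$ be the largest power of two not exceeding $3^{-j-1} \eta N$. By the choice of $c$, both $\eta$ and $\gamma$ exceed $N^{-\rho}$ by a fixed power of $N$. In particular $H \geq N^{1-\rho}$ and $|\mathscr{E}| \leq \frac13 |\mathscr{G}_j|$. The number of $g \in (-N,N)^j$ with $|v \cdot g| < H$ for some nonzero $v \in \{-1,0,1\}^j$ is at most $3^j \cdot 2H (2N)^{j-1} \leq \frac13 |\mathscr{G}_j|$. Hence Theorem \ref{weight} applies to at least a third of the $g \in \mathscr{G}_j$.

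Fix such a $g$. The function $\Gamma_{j+1}(g,\cdot)$ is positive definite, so by Herglotz's theorem $\Gamma_{j+1}(g,h) = \int e(h\theta)\, d\nu(\theta)$ for a positive measure $\nu$ of mass at most $1$. We have $\widehat{K_N}(\theta) = |\E_{n \in [N]} e(n\theta)|^2$, and $H$ divides $N$, so $0 \leq \widehat{K_N} \leq \widehat{K_H}$. Therefore $\Gamma_j(g) = \int \widehat{K_N}\, d\nu \geq 0$, and by (3)
\[ \sum_h \Psi(h) \Gamma_{j+1}(g,h) = \int \widehat\Psi\, d\nu \geq \Gamma_j(g) - N^{-\rho} \gtrapprox \gamma. \]
By (1) and (2), the sum of $|\Gamma_{j+1}(g,h)|$ over those $|h| < H$ with $(g,h) \in \PP_{j+1}$ is $\gtrapprox \gamma H$. There are fewer than $2H$ terms, each at most $1$, so $\gtrapprox \gamma H$ of them are $\gtrapprox \gamma$. Collecting the resulting pairs $(g,h)$ gives a set $\mathscr{G}_{j+1}$ of size $\gtrapprox \eta^2 \gamma N^{j+1} \gtrapprox \gamma^{2^{j+1}-1} N^{j+1}$.
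\end{proof}

\begin{proof}[Proof of Corollary \ref{ergodic}]
Let $\Gamma(h)$ be the measure of the intersection. As a function of $h_i$ it has the form $\langle F \circ T_i^{h_i}, F \rangle$, where $F$ is the indicator of the intersection formed from the other $k-1$ maps. It is therefore positive definite. Moreover
\[ \sum_{h_i} K_N(h_i) \langle F \circ T_i^{h_i}, F \rangle = \Vert \E_{n \in [N]} F \circ T_i^n \Vert_2^2 \geq \Big( \int F \Big)^2. \]
Applying this $k$ times, together with Jensen's inequality, gives $\gamma \geq \alpha^{2^k}$. Now use Theorem \ref{vdc} with a large enough power of two $N \asymp \alpha^{-2^k/c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Regard $A \subset [N]$ as a subset of $\Z/2N\Z$, and let every $T_i$ be $x \mapsto x+1$. Unless $|A| \ll N^{1-1/C_k}$, Corollary \ref{ergodic} gives a cube modulo $2N$ in $A$ with $h \in \PP_k \cap (-N,N)^k$. If $a, a' \in [N]$ and $a' - a \equiv h_i \pmod{2N}$, then $a' - a = h_i$. So this is a cube in the integers.
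\end{proof}

It remains to prove Theorem \ref{weight}.

\section{Outline of the argument and plan of the paper}

Let $n$ run over the nonzero values of $|v \cdot g|$. We want $|h|+1$ and all the numbers $n \pm h + 1$ to be prime. When $j=0$, Green's construction \cite[Section 3]{green} multiplies $\Lambda'(|h|+1)$ by two further weights. A sieve weight at $|h|-1$ makes the forbidden residues modulo each prime symmetric, and a weight resembling a power of the divisor function favours the residue $0$. Together they make the local Fourier coefficients nonnegative.

We use the same two weights. The new forbidden residues $\pm(n+1)$ are already symmetric. They are also nonzero modulo every small prime, precisely because the earlier edges were chosen to make $n+1$ prime. This is what allows the construction to be iterated.

The main difficulty is to show that, for all but a polynomially small proportion of $g$, the prime constellations follow their local model with a polynomially small error. This requires power savings in Gowers norms of every order, and we obtain them without any inverse theorem. The key step is Proposition \ref{lowering}: if a Dirichlet convolution $\alpha * \beta$ has large $U^{s+2}$ norm, then $\beta$ has large $U^{s+1}$ norm. Since $\beta$ can be taken to be a piece of the M\"obius function, an induction on $s$ reduces everything to exponential sums.

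The uniformity estimate is proved in Part \ref{part-unif}, which does not depend on the rest of the paper. The weight is constructed in Part \ref{part-weight}.

\part{Higher uniformity of an approximant for the primes}\label{part-unif}

\section{Statement and linear sums}

We use the approximant of Heath-Brown \cite{hb},
\[ \Lambda_Q(n) := \sum_{q \leq Q} \frac{\mu(q)}{\phi(q)} c_q(n). \]

\begin{theorem}\label{uniform}
Let $s \geq 2$, let $\sigma > 0$ be sufficiently small in terms of $s$, and put $Q = N^\sigma$. Then $\Vert \Lambda' - \Lambda_Q \Vert_{U^s[N]} \ll N^{-c}$ for some $c = c(s,\sigma) > 0$.
\end{theorem}

We may assume that $\sigma_0 \leq \frac19$ in Theorem Z. By a theorem of Baker and Harman \cite{bh}, that theorem implies that for some $c > 0$
\begin{equation}\label{mu-fourier} \sup_\theta \Big| \sum_{n \leq N} \mu(n) e(n\theta) \Big| \ll N^{1-c}. \end{equation}
It also implies that
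\begin{equation}\label{lam-fourier} \sup_\theta \Big| \sum_{n \leq N} (\Lambda - \Lambda_Q)(n) e(n\theta) \Big| \lessapprox N Q^{-1/6} \qquad (Q \leq N^{\sigma_0}). \end{equation}
This is \cite[Proposition 4.6]{green}, in which the approximant $\Lambda_{\sharp,Q,\sigma_0}$ equals $\Lambda_Q$ when there are no zeros with $\Re s \geq 1-\sigma_0$.

The Gowers norms of a short divisor sum can be estimated directly. Since $1_{d \mid n} = d^{-1} \sum_{q \mid d} c_q(n)$, any function $\sum_{d \leq R} a_d 1_{d \mid n}$ with $R \leq N$ and $a_d \lessapprox 1$ can be written as
\begin{equation}\label{ram} T(n) = \sum_{q \leq R} t_q c_q(n) \end{equation}
with $t_q \lessapprox 1/q$. The function $\Lambda_Q$ has this form as well.

\begin{lemma}\label{typeI}
Let $s \geq 2$, $\kappa = 2^{-s-2}$ and $R \leq N^\kappa$. Let $T$ be as in \eqref{ram}, with $|t_q| \leq \min(\eps, K/q)$ for some $K \geq 1$. Then $\Vert T \Vert_{U^s[N]} \ll K(\eps^\kappa + N^{-\kappa})$.
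\end{lemma}

\begin{proof}
Expand $\Vert T \Vert_{U^s[N]}^{2^s}$ as a sum over tuples $\mathbf{q} = (q_\omega)_{\omega \in \{0,1\}^s}$ with $q_\omega \leq R$. Let $\ell \leq R^{2^s}$ be the least common multiple of the $q_\omega$. The function
\[ (x,h) \mapsto \prod_\omega q_\omega^{-1} c_{q_\omega}(x + \omega \cdot h) \]
is $1$-bounded and $\ell$-periodic in each variable. Let $A(\mathbf{q})$ be its mean. Its sum over any convex subset of $[-N,N]^{s+1}$ is $O(N^{s+1} |A(\mathbf{q})| + \ell N^s)$. Also $q|t_q|$ is at most $K$, and at most $K (q\eps)^\kappa$. Hence
\[ \Vert T \Vert_{U^s[N]}^{2^s} \ll (K \eps^\kappa)^{2^s} \sum_{\mathbf{q}} \ell^{1/4} |A(\mathbf{q})| + K^{2^s} R^{2^{s+1}} N^{-1}. \]
The last term is at most $K^{2^s} N^{-1/2}$, so it suffices to show that the sum over $\mathbf{q}$ is $O(1)$.

The mean $A(\mathbf{q})$ is a product of local factors. For $a \geq 1$, the function $p^{-a} c_{p^a}(n) = 1_{p^a \mid n} - p^{-1} 1_{p^{a-1} \mid n}$ has mean zero and mean modulus at most $2p^{-a}$. So the local factor at $p$ vanishes if exactly one $q_\omega$ is divisible by $p$. Suppose that at least two are, and that $p^a$ exactly divides $\ell$. Any two of the forms $x + \omega \cdot h$ are independent and uniform modulo $p^a$, so the local factor has modulus at most $4p^{-a-1}$. Therefore
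\[ \sum_{\mathbf{q}} \ell^{1/4} |A(\mathbf{q})| \leq \prod_p \Big( 1 + 4\sum_{a \geq 1} (a+1)^{2^s} p^{-1-3a/4} \Big) \ll 1. \qedhere \]
\end{proof}

\begin{corollary}\label{typeI-cor}
Let $s$, $\kappa$, $R$ be as in Lemma \ref{typeI}, and let $T$ be as in \eqref{ram} with $t_q \lessapprox 1/q$. Suppose that $\sup_\theta |\sum_{n \leq N} T(n) e(n\theta)| \ll N^{1-c}$, where $0 < c \leq \frac12$. Then $\Vert T \Vert_{U^s[N]} \lessapprox N^{-c\kappa}$.
\end{corollary}

\begin{proof}
The frequencies of $T$ are $R^{-2}$-separated, and $\sum_\xi |T^\wedge(\xi)| \lessapprox R$. So $t_q - \E_{n \in [N]} T(n) e(-n/q) \lessapprox R^3/N$, which gives $t_q \ll N^{-c}$. Now apply Lemma \ref{typeI}.
\end{proof}

\section{A Diophantine lemma}

An expression $\sum_j \phi_j(x + m v_j)$ behaves, on average over $x$, like a polynomial in $m$, since its alternating sums over suitable cubes vanish. The function $\theta/m$ does not behave in this way. The next lemma makes the contrast quantitative.

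\begin{lemma}\label{dioph}
For every $J \geq 1$ there is $C$ such that the following holds. Let $X$ be a finite abelian group, let $v_1,\dots,v_J \in X$, let $\phi_1,\dots,\phi_J : X \to \R/\Z$ be arbitrary, and put
\[ \xi(x,m) := \sum_{j=1}^J \phi_j(x + m v_j). \]
Let $0 < \eta \leq \frac12$, $\eps > 0$, $\theta \in \R/\Z$ and $M \geq \eta^{-C}$. Suppose that $\Vert m\xi(x,m) - \theta \Vert \leq \eps$ for a proportion at least $\eta$ of the pairs $(x,m) \in X \times [M]$. Then $\Vert q\theta \Vert \leq \eta^{-C} \eps$ for some positive integer $q \leq \eta^{-C}$.
\end{lemma}

\begin{proof}
We may assume that $\eps \leq \frac14$. The function $\psi(y) = \max(1 - \Vert y \Vert/2\eps, 0)$ has nonnegative Fourier coefficients with sum $1$. Put
\[ D(m) := \E_{x \in X}\, \psi(m\xi(x,m) - \theta). \]
Then $0 \leq D \leq 1$ and $\sum_{m \leq M} D(m) \geq \frac12 \eta M$.

\emph{Step 1. Control by a Gowers norm.} We claim that, for any function $w$,
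\begin{equation}\label{dual} \Big| \sum_{m \leq M} w(m) D(m) \Big| \ll M \Vert w \Vert_{U^{2J}[M]}. \end{equation}
After expanding $\psi$, it is enough to prove this with $D(m)$ replaced by $\E_x e(\ell m \xi(x,m))$, uniformly in $\ell \in \Z$. Use \eqref{averaging} to write $m = \Sigma u$ with $u \in \Z^{2J}$, and replace $x$ by $x - \sum_{i \leq J} (u_i + u_{J+i}) v_i$. The $j$th term of $\xi$ becomes
\[ \Phi_j := \phi_j\Big( x + \sum_{i \leq J} (u_i + u_{J+i})(v_j - v_i) \Big), \]
which involves neither $u_j$ nor $u_{J+j}$. Now $m\Phi_j = u_j \Phi_j + (m - u_j) \Phi_j$, where the first summand does not involve $u_{J+j}$ and the second does not involve $u_j$. So for each $x$ the phase is a product of $1$-bounded functions, each omitting one of the variables, and \eqref{dual} follows from Lemma \ref{vn}.

\emph{Step 2. A small prime factor.} We now pass to a short variable, in the spirit of the Daboussi--K\'atai argument \cite{katai}. Let $B = \eta^{-C_0}$, with $C_0$ large in terms of $J$, and let $\mathscr{Q}$ be the set of primes in $(B,2B]$. Take
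\[ w(m) := \E_{p \in \mathscr{Q}}\, c_p(m) = \E_{p \in \mathscr{Q}}\, p 1_{p \mid m} - 1. \]
This has the form \eqref{ram}, with coefficients $t_p \ll B^{-1} \log B$. If $C$ is large in terms of $C_0$ and $J$, then Lemma \ref{typeI} applies and gives $\Vert w \Vert_{U^{2J}[M]} \ll B^{-\kappa/2}$, where $\kappa = 2^{-2J-2}$. By \eqref{dual},
\[ 2B \sum_{n \leq M/B} \E_{p \in \mathscr{Q}} D(pn) \geq \E_{p \in \mathscr{Q}}\, p \sum_{n \leq M/p} D(pn) \geq \tfrac14 \eta M. \]
Fix $n$ with $\E_p D(pn) \geq \eta/8$. Then $\Vert pn\, \xi(x,pn) - \theta \Vert \leq 2\eps$ for a proportion at least $\eta/8$ of the pairs $(x,p) \in X \times \mathscr{Q}$.

\emph{Step 3. A cube of primes.} Let $I = [-2JB, 2JB] \cap \Z$. For $x \in X$ and $u \in I^J$ put
\[ \zeta_x(u) := n\,\xi\Big( x - n\sum_i u_i v_i,\ n\Sigma u \Big) = \sum_{j=1}^J n \phi_j\Big( x + n \sum_i u_i (v_j - v_i) \Big). \]
Each $p \in \mathscr{Q}$ equals $\Sigma u$ for $\gg B^{J-1}$ elements $u \in I^J$. So there is an $x$ for which
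\[ \mathscr{U} := \{ u \in I^J : \Sigma u \in \mathscr{Q},\ \Vert (\Sigma u) \zeta_x(u) - \theta \Vert \leq 2\eps \} \]
has density $\gg \eta/\log B$ in $I^J$.

For $u^0, u^1 \in I^J$ and $\omega \in \{0,1\}^J$ write $u^\omega = (u_1^{\omega_1},\dots,u_J^{\omega_J})$. By \eqref{box}, a proportion $\gg (\eta/\log B)^{2^J}$ of the pairs $(u^0,u^1)$ have every $u^\omega$ in $\mathscr{U}$. The proportion for which two of the sums $\Sigma u^\omega$ agree is $O(1/B)$. Since $C_0$ is large, we can choose a pair such that every $u^\omega$ lies in $\mathscr{U}$ and the primes $p_\omega := \Sigma u^\omega$ are distinct.

The $j$th term of $\zeta_x(u)$ does not involve $u_j$, and so $\sum_\omega (-1)^{\Sigma\omega} \zeta_x(u^\omega) = 0$. Multiply this by $\Pi := \prod_\omega p_\omega$, and use the fact that $p_\omega \zeta_x(u^\omega)$ is within $2\eps$ of $\theta$. We obtain
\[ \Vert q\theta \Vert \leq 2^{J+1} \Pi \eps, \qquad \text{where} \quad q := \Big| \sum_\omega (-1)^{\Sigma\omega} \Pi/p_\omega \Big|. \]
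Each $p_\omega$ divides all but exactly one of the terms of the last sum, so $q \neq 0$. Finally $q \leq 2^J \Pi$ and $\Pi \leq (2B)^{2^J}$.
\end{proof}

\section{Degree lowering for convolutions}

The next proof follows the degree lowering scheme of Peluse \cite{peluse} and of Peluse and Prendiville \cite{pp}. Its second step is a form of their dual--difference interchange, carried out within residue classes. Lemma \ref{dioph} takes the place of their major arc input.

\begin{proposition}\label{lowering}
For every $s \geq 1$ there is $C$ such that the following holds. Let $M, L$ be positive integers and $N = 2ML$. Let $\alpha$ be supported on $(M,2M]$ and $\beta$ on $[L]$, and suppose that $\alpha$, $\beta$ and $f := \alpha * \beta$ are all $1$-bounded. Let $0 < \delta \leq \frac12$ and $M \geq \delta^{-C}$. If $\Vert f \Vert_{U^{s+2}[N]} \geq \delta$, then $\Vert \beta \Vert_{U^{s+1}[L]} \geq \delta^C$.
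\end{proposition}

\begin{proof}
In this proof $X \succsim Y$ means that $X \geq \delta^{O_s(1)} Y$.

\emph{Step 1. Choosing frequencies.} By Parseval's identity,
\[ N^{s+3} \Vert f \Vert_{U^{s+2}[N]}^{2^{s+2}} = \sum_{h \in \Z^s} \int_0^1 |\widehat{\Delta_h f}|^4 \leq N^2 \sum_{h \in \Z^s} \sup |\widehat{\Delta_h f}|. \]
Hence there are a function $\phi : \Z^s \to \R/\Z$ and a $1$-bounded function $z$, supported on $(-N,N)^s$, such that
\begin{equation}\label{freq} \sum_{x \in [N]} \sum_{h \in \Z^s} z(h) e(\phi(h) x) \Delta_h f(x) \succsim N^{s+1}. \end{equation}
Only the values of $\phi$ on $(-N,N)^s$ matter, so we may take $\phi$ to be $2N$-periodic in each variable. We regard it as a function on $X := (\Z/2N\Z)^s$.

\emph{Step 2. Cauchy--Schwarz within residue classes.} We have $\Delta_h f(x) = f(x + \Sigma h) \prod_{i \leq s} b_i(x,h)$, where $b_i$ is $1$-bounded and does not involve $h_i$. Expand
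\[ f(x + \Sigma h) = \sum_{m \mid x + \Sigma h} \alpha(m) \beta\big((x + \Sigma h)/m\big). \]
For each $m \in (M,2M]$ write $h = r + mt$, with $r \in [m]^s$ and $t \in [-2L,2L]^s$. The divisibility condition becomes $m \mid x + \Sigma r$, and there are $O(M^{s+1} L)$ triples $(m,r,x)$ with $x \in [N]$ which satisfy it. For each of them put
\[ \Phi_{m,r,x}(t) := z(r + mt)\, e(\phi(r+mt) x)\, \beta\Big( \frac{x + \Sigma r}{m} + \Sigma t \Big). \]
Apply H\"older's inequality over the triples, and then \eqref{box} in $t$. From \eqref{freq} we get
\[ \sum_{m,r,x}\ \sum_{t^0, t^1 \in \Z^s}\ \prod_{\omega \in \{0,1\}^s} \mathcal{C}^{s - \Sigma\omega} \Phi_{m,r,x}(t^\omega) \succsim M^{s+1} L^{2s+1}, \]
where $\mathcal{C}$ is complex conjugation. The inner sum is nonnegative for each triple, so we may drop the condition $x \in [N]$.

Now substitute $h = r + mt^0$, $t = t^1 - t^0$ and $x = mn - \Sigma h$. Up to a $1$-bounded factor which does not depend on $n$, the product is $\Delta_t \beta(n)\, e(nm\, \xi_t(h,m))$, where
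\[ \xi_t(h,m) := \sum_{\omega \in \{0,1\}^s} (-1)^{s - \Sigma\omega} \phi\big( h + m(\omega_1 t_1, \dots, \omega_s t_s) \big). \]
The product vanishes unless $h \in (-N,N)^s$ and $t \in (-L,L)^s$. Writing $S_t := \widehat{\Delta_t \beta}$ and summing over $n$, we conclude that
\begin{equation}\label{interchange} \E_{t \in (-L,L)^s}\, \E_{h \in X}\, \E_{m \in [2M]}\, |S_t(m\xi_t(h,m))| \succsim L. \end{equation}

\emph{Step 3. The frequencies are major arc.} We have $|S_t| \leq L$. So by \eqref{interchange} there are $\eta \succsim 1$ and a set $\mathscr{T}$ of $\succsim L^s$ values of $t$, for each of which $|S_t(m\xi_t(h,m))| \geq \eta L$ holds for a proportion at least $\eta$ of the pairs $(h,m)$.

Fix $t \in \mathscr{T}$. By the large sieve, a maximal $L^{-1}$-separated subset of $\{ \theta : |S_t(\theta)| \geq \eta L \}$ has at most $2\eta^{-2}$ elements. One of them, say $\theta_t$, therefore satisfies
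\[ \Vert m \xi_t(h,m) - \theta_t \Vert \leq L^{-1} \]
for a proportion at least $\frac12 \eta^3$ of the pairs $(h,m) \in X \times [2M]$. The function $\xi_t$ has the form required by Lemma \ref{dioph}, with $J = 2^s$. Since $M \geq \delta^{-C}$, that lemma gives a positive integer $q_t \leq \delta^{-O(1)}$ with $\Vert q_t \theta_t \Vert \leq \delta^{-O(1)} L^{-1}$.

\emph{Step 4. Conclusion.} All the $\theta_t$ therefore lie in a union of $\delta^{-O(1)}$ arcs of length $\eta/20L$. One of these arcs contains $\theta_t$ for $\succsim L^s$ values of $t$. Let $\theta$ be its centre. Since $|S_t'| \leq 2\pi L^2$, we have $|S_t(\theta)| \geq \frac12 \eta L$ for these $t$. Hence
\[ \sum_{u \in \Z} e(u\theta) \sum_{t \in \Z^s} \sum_{n \in \Z} \Delta_t (\Delta_u \beta)(n) = \sum_t |S_t(\theta)|^2 \succsim L^{s+2}. \]
For each $u$ the sum over $t$ and $n$ is nonnegative, because $s \geq 1$. So the left side is at most $L^{s+2} \Vert \beta \Vert_{U^{s+1}[L]}^{2^{s+1}}$.
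\end{proof}

\section{Proof of the uniformity estimate}

In this section $c$ denotes a positive constant, depending on $s$ (and, at the end, on $\sigma$), whose value may change from line to line.

\begin{proposition}\label{mobius}
For every $s \geq 2$ we have $\Vert \mu \Vert_{U^s[N]} \ll N^{-c}$.
\end{proposition}

\begin{proof}
The case $s = 2$ follows from \eqref{mu-fourier} and Parseval's identity. Let $s \geq 3$, and assume the result for $s-1$. Put $\kappa = 2^{-s-2}$, and let $U$ be the largest power of two not exceeding $N^{\kappa/2}$. Write $\mu_0 = \mu 1_{[U]}$ and $\mu_1 = \mu - \mu_0$. Expanding $\mu = \mu * \mu * 1$ gives Vaughan's identity
\[ \mu = 2\mu_0 - T + F, \qquad T := \mu_0 * \mu_0 * 1, \qquad F := (\mu_1 * 1) * \mu_1. \]

On $[N]$, the function $F$ is a sum of $O(\log^2 N)$ convolutions $\alpha * \beta$ with
\[ \alpha = (\mu_1 * 1) 1_{(M,2M]}, \qquad \beta = \mu 1_{(L/2,L]}, \]
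where $M, L \geq U$ are powers of two and $ML \leq 2N$. By the divisor bound there is $Z \lessapprox 1$ such that $\alpha/Z$ and $(\alpha * \beta)/Z$ are $1$-bounded. By the inductive hypothesis $\Vert \beta \Vert_{U^{s-1}[L]} \ll U^{-c}$. Apply Proposition \ref{lowering} to $\alpha/Z$ and $\beta$, taking $\delta = U^{-c'}$ with $c' > 0$ sufficiently small. Its conclusion fails for large $N$, so $\Vert \alpha * \beta \Vert_{U^s[2ML]} \leq Z\delta$. By \eqref{cutoff} and the triangle inequality, $\Vert F \Vert_{U^s[N]} \ll N^{-c}$.

Trivially $\Vert \mu_0 \Vert_{U^s[N]} \ll N^{-c}$. By \eqref{mu-fourier} and \eqref{fourier-gowers}, the exponential sums of $T = 2\mu_0 + F - \mu$ over $[N]$ are therefore $O(N^{1-c})$. Since $T$ is a divisor sum of level $U^2 \leq N^\kappa$, Corollary \ref{typeI-cor} gives $\Vert T \Vert_{U^s[N]} \ll N^{-c}$. This closes the induction.
\end{proof}

We pass from $\mu$ to $\Lambda$ by the decomposition used in \cite[Section 12]{gt}.

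\begin{proof}[Proof of Theorem \ref{uniform}]
Let $\kappa = 2^{-s-2}$ and $R = N^\kappa$, and suppose that $\sigma \leq \min(\kappa,\sigma_0)$. We have $\Lambda - \Lambda_Q = T - F$, where
\[ T(n) := -\sum_{d \mid n,\ d \leq R} \mu(d) \log d - \Lambda_Q(n), \qquad F(n) := \sum_{d \mid n,\ d > R} \mu(d) \log d. \]
For $m \leq N/R$ put $L_m = \lfloor N/m \rfloor$ and $\beta_m(d) = \mu(d) (\log d) 1_{R < d \leq L_m}$. Then $(F1_{[N]})(n) = \sum_{m \mid n,\ m \leq N/R} \beta_m(n/m)$. By Proposition \ref{mobius} and partial summation, $\Vert \beta_m \Vert_{U^s[L_m]} \lessapprox R^{-c}$.

Since $F \lessapprox 1$ on $[N]$, we may write
\[ N^{s+1} \Vert F \Vert_{U^s[N]}^{2^s} = \sum_{x \in [N]}\ \sum_{h \in (-N,N)^s} (F1_{[N]})(x + \Sigma h) \prod_{i \leq s} b_i(x,h), \]
where $b_i \lessapprox 1$ does not involve $h_i$. Insert the expansion of $F1_{[N]}$. For fixed $m$ and $x$, the condition $m \mid x + \Sigma h$ confines $h$ to $m^{s-1}$ residue classes modulo $m$. By Lemma \ref{vn}, each class contributes $\lessapprox L_m^s R^{-c}$. The total is
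\[ \lessapprox \sum_{m \leq N} N m^{s-1} (N/m)^s R^{-c} \lessapprox N^{s+1} R^{-c}, \]
and so $\Vert F \Vert_{U^s[N]} \ll N^{-c}$.

By \eqref{lam-fourier} and \eqref{fourier-gowers}, the exponential sums of $T$ over $[N]$ are $O(N^{1-c})$. Corollary \ref{typeI-cor} now gives $\Vert T \Vert_{U^s[N]} \ll N^{-c}$. Finally $\Vert \Lambda - \Lambda' \Vert_{U^s[N]}^{2^s} \lessapprox N^{-1/2}$, because there are $O(N^{1/2})$ proper prime powers in $[N]$.
\end{proof}

\part{The construction of the weight}\label{part-weight}

\section{Truncated Euler products}

Fix an integer $m \geq 2$. Given an integer $a$ and real numbers $\lambda_p$ with $|\lambda_p| \leq m$, put $w_p(h) = \lambda_p (1_{p \mid h-a} - p^{-1})$. We call
\[ W(h) := \sum_{q \leq Y} \mu^2(q) \prod_{p \mid q} w_p(h) \]
a \emph{truncated product} with centre $a$ and level $Y$. Taking $\lambda_p = -p/(p-1)$ gives $W(h) = \Lambda_Y(h-a)$, and in that case $1 + w_p(h) = \frac{p}{p-1} 1_{p \nmid h-a}$. For $Y \leq N$ we have
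\begin{equation}\label{W-bounds} W(h) \lessapprox 1 \quad (0 < |h-a| \leq N^2), \qquad \sum_\xi |W^\wedge(\xi)| \lessapprox Y. \end{equation}
The first bound follows from $|W| \leq \prod_{p \leq Y} (1 + |w_p|)$ and the second from $\sum_\xi |w_p^\wedge(\xi)| \leq m$, using the divisor bound in each case.

The next lemma compares a product of such functions with its completion. It plays the role that \cite[Proposition 9.1]{green} plays for three factors, with a weaker exponent that is sufficient here.

\begin{lemma}\label{truncate}
Let $W_0,\dots,W_m$ be truncated products with local terms $w_{i,p}$, distinct centres $a_i \in [-N^2,N^2]$, and levels in $[R,Q]$, where $Q \leq N$. Put
\[ G_* := \prod_{i=0}^m W_i, \qquad G := \prod_{p \leq Q} \prod_{i=0}^m (1 + w_{i,p}). \]
Then $G^\wedge(\xi) \lessapprox 1$ and $G_*^\wedge(\xi) - G^\wedge(\xi) \lessapprox R^{-1/2}$ for all $\xi \in \Q/\Z$.
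\end{lemma}

\begin{proof}
Both coefficients vanish unless $\xi = \sum_{p \leq Q} \xi_p$ with $p\xi_p = 0$, so suppose that $\xi$ has this form. For $I \subset \{0,\dots,m\}$ let $w_{I,p} = \prod_{i \in I} w_{i,p}$. By the Chinese remainder theorem,
\[ G^\wedge(\xi) = \sum_{(I_p)} \prod_{p \leq Q} w_{I_p,p}^\wedge(\xi_p). \]
The coefficient $G_*^\wedge(\xi)$ is a subsum, and in every omitted term the primes with $I_p \neq \emptyset$ have product greater than $R$. By Rankin's trick it suffices to prove that
\[ \prod_{p \leq Q} \Big( 1_{\xi_p = 0} + p^{1/2} \sum_{I \neq \emptyset} |w_{I,p}^\wedge(\xi_p)| \Big) \lessapprox 1. \]
For $I \neq \emptyset$, the mean of $|w_{I,p}|$ is $O(1/p)$. So the factors with $\xi_p \neq 0$ are $O(p^{-1/2})$, and their product is $O(1)$. The factors with $p \mid \prod_{i < i'} (a_i - a_{i'})$ are each $O(1)$, and their product is $\lessapprox 1$ by the divisor bound. For any other prime, $\xi_p = 0$ and the centres are distinct modulo $p$. Then $w_{I,p}$ has mean zero if $|I| = 1$, and mean $O(p^{-2})$ if $|I| \geq 2$. So the factor is $1 + O(p^{-3/2})$.
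\end{proof}

Let $B_R$ be the truncated product with centre $0$, level $R$ and coefficients $\lambda_p = \min(m,p)$. The reason for this choice is the following positivity property.

\begin{lemma}\label{positive}
Let $\mathscr{A} = -\mathscr{A}$ be a set of $m$ integers, none of which is divisible by a prime $p \leq Q$. Put $\lambda_p = \min(m,p)$ and $G = \prod_{p \leq Q} G_p$, where
\[ G_p(h) := \big( 1 + \lambda_p (1_{p \mid h} - p^{-1}) \big) \prod_{a \in \mathscr{A}} \frac{p}{p-1} 1_{p \nmid h-a}. \]
Then $G^\wedge \geq 0$ everywhere, and $G^\wedge(0) \gg 1$.
\end{lemma}

\begin{proof}
Let $S$ be the image of $\mathscr{A}$ in $\Z/p\Z$. It is symmetric and does not contain $0$, so
\[ (1 - 1/p)^m G_p = (1 - \lambda_p/p)(1 - 1_S) + \lambda_p 1_{\{0\}}. \]
For $p \nmid t$, the coefficient of the right side at $t/p$ is
\[ \frac1p \Big( \lambda_p - \Big(1 - \frac{\lambda_p}{p}\Big) \sum_{a \in S} \cos \frac{2\pi a t}{p} \Big). \]
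This equals $1$ if $p \leq m$. It is nonnegative if $p > m$, because $|S| \leq m$. The coefficient at $0$ is $1 - (1 - \lambda_p/p)|S|/p$. Hence $G_p^\wedge(0) \geq 1$ for $p \leq m$, while for $p > m$ we have $G_p^\wedge(0) \geq (1 - 1/p)^{-m}(1 - m/p)$, which is positive and equal to $1 + O(p^{-2})$. Now multiply over $p$.
\end{proof}

\section{The weight and the end of the proof}

We now prove Theorem \ref{weight}. Throughout this section $v$ ranges over $\{-1,0,1\}^j$. Set
\[ m := 3^j + 1, \qquad s := 4 \cdot 3^j - 1, \qquad X := (j+1)N, \qquad Q := X^\sigma, \]
where $\sigma \leq \frac{1}{10(m+1)}$ is small enough for Theorem \ref{uniform} to apply. Fix $0 < c \leq \sigma$ such that $\Vert \Lambda' - \Lambda_Q \Vert_{U^s[X]} \ll N^{-c}$, and put
\[ \rho := c/50, \qquad R := N^{3\rho}. \]

\subsection{The exceptional set}

Define even functions
\[ P(n) := \Lambda'(|n|+1) 1_{0 < |n| < X}, \qquad P_Q(n) := \Lambda_Q(|n|+1) 1_{0 < |n| < X}. \]
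Both are $\lessapprox 1$, the second by \eqref{W-bounds}. For $g \in (-N,N)^j$ let
\[ E_g(h) := \prod_v P(h + v \cdot g) - \prod_v P_Q(h + v \cdot g). \]

\begin{lemma}\label{typical}
We have $\sum_{g \in (-N,N)^j} \sup_\theta |\widehat{E_g}(\theta)|^4 \lessapprox N^{j+4-c}$.
\end{lemma}

\begin{proof}
Choose a prime $N' \in (10X,20X)$, and regard $P$ and $P_Q$ as functions on $\Z/N'\Z$. Then $\Vert P - P_Q \Vert_{U^s(\Z/N'\Z)} \ll N^{-c}$, after splitting into positive and negative $n$ (and decreasing $c$ if necessary). The formula for $E_g$ now makes sense for all $g \in (\Z/N'\Z)^j$. When $g \in (-N,N)^j$ it agrees with the original function, which is supported on $(-X,X)$. For such $g$, the Cauchy--Schwarz inequality gives
\[ |\widehat{E_g}(\theta)|^4 \leq 4X \sum_{u \in \Z} \Big| \sum_{h \in \Z} \Delta_u E_g(h) \Big|^2 \ll N^4 \Vert E_g \Vert_{U^2(\Z/N'\Z)}^4. \]
By positivity it is enough to show that
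\[ \E_{g \in (\Z/N'\Z)^j}\, \E_{h, u_1, u_2 \in \Z/N'\Z} \prod_{\omega \in \{0,1\}^2} E_g(h + \omega \cdot u) \lessapprox N^{-c}. \]
Telescope each $E_g$. This produces $O(1)$ averages of products over the $s+1$ linear forms $h + v \cdot g + \omega \cdot u$. Every factor is $P$, $P_Q$ or $P - P_Q$, and the last of these occurs in each product. The forms are distinct and have the same nonzero coefficient of $h$, so no two are proportional. The bound follows from \eqref{gvn}.
\end{proof}

Let $\mathscr{E}$ consist of those $g \in (-N,N)^j$ for which either $\sup |\widehat{E_g}| > N^{1-10\rho}$, or $v \cdot g = v' \cdot g$ for some $v \neq v'$. By Lemma \ref{typical} there are $\lessapprox N^{j-10\rho}$ tuples of the first kind, and there are $O(N^{j-1})$ of the second. So $|\mathscr{E}| \leq N^{j-\rho}$ for large $N$.

\subsection{Definition of the weight}

Let $g$ and $H$ be as in Theorem \ref{weight}, and put
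\[ \mathscr{A} := \{ \pm(|v \cdot g| + 1) : v \in \{-1,0,1\}^j \}. \]
Since $g \notin \mathscr{E}$, this set has exactly $m$ elements. Since $g \in \PP_j$, the modulus of each element is either $1$ or a prime exceeding $H$, and $H > Q$. So Lemma \ref{positive} applies. Let $G$ be the function defined there, and let $\mathfrak{S} := G^\wedge(0) \gg 1$. Put $V(h) := \Lambda_R(h-1) B_R(h)$, and define
\[ \Psi(h) := \mathfrak{S}^{-1} 1_{|h| \geq 2}\, K_H(h)\, V(|h|) \prod_v P(h + v \cdot g). \]
This function is real and even. Property (1) holds because $\Psi(h) \neq 0$ forces every $|h + v \cdot g| + 1$ to be prime. Property (2) follows from \eqref{W-bounds}.

\subsection{Positivity}

It remains to verify (3). Let $K^+(h) := K_H(h) 1_{h \geq 2}$. Then
\begin{equation}\label{K-bounds} \widehat{K^+}(\theta) \ll \min\Big(1, \frac{1}{H \Vert \theta \Vert}\Big), \qquad 2 \Re \widehat{K^+} = \widehat{K_H} + O(H^{-1}), \end{equation}
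the first estimate being obtained by partial summation.

Suppose that $0 < h < H$ and $v \neq 0$, and write $n = |v \cdot g| \geq H$. Since $\Lambda_Q$ is even,
\[ P_Q(h + v \cdot g) P_Q(h - v \cdot g) = \Lambda_Q(h + n + 1) \Lambda_Q(h - n - 1). \]
So on the support of $K^+$, the function $V(h) \prod_v P_Q(h + v \cdot g)$ agrees with the periodic function
\[ G_*(h) := B_R(h) \Lambda_R(h-1) \prod_{a \in \mathscr{A} \setminus \{1\}} \Lambda_Q(h-a). \]
It follows that
\begin{equation}\label{split} \mathfrak{S} \widehat\Psi = 2\Re\, \widehat{K^+ G_*} + 2\Re\, \widehat{K^+ V E_g}. \end{equation}

By \eqref{W-bounds}, \eqref{K-bounds} and the definition of $\mathscr{E}$, the second term has modulus at most
\[ 2 \Big( \int_0^1 |\widehat{K^+}| \Big) \Big( \sum_\xi |V^\wedge(\xi)| \Big) \sup |\widehat{E_g}| \lessapprox H^{-1} R^2 N^{1-10\rho} \leq N^{-3\rho}. \]

For the first term we have
\[ \widehat{K^+ G_*}(\theta) = \sum_\xi G_*^\wedge(\xi) \widehat{K^+}(\theta + \xi). \]
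The function $G_*$ is a product of $m+1$ truncated products with distinct centres, and its completion in the sense of Lemma \ref{truncate} is $G$. Its frequencies have denominator at most $D := Q^{m+1} \leq N^{1/8}$. Among all fractions with denominator at most $D$, let $\xi_0$ be nearest to $-\theta$. These fractions are $D^{-2}$-separated and $G_*^\wedge \lessapprox 1$, so by \eqref{K-bounds} the terms with $\xi \neq \xi_0$ contribute $\lessapprox D^2/H \leq N^{-1/2}$. In the remaining term, Lemma \ref{truncate} allows us to replace $G_*^\wedge(\xi_0)$ by the real number $G^\wedge(\xi_0)$, with an error $\lessapprox R^{-1/2}$. Thus \eqref{K-bounds} and \eqref{split} give
\[ \widehat\Psi(\theta) - \frac{G^\wedge(\xi_0)}{\mathfrak{S}} \widehat{K_H}(\theta + \xi_0) \lessapprox N^{-3\rho/2}. \]

If $\xi_0 = 0$, the subtracted term is $\widehat{K_H}(\theta)$, and (3) follows. If $\xi_0 \neq 0$, the subtracted term is nonnegative by Lemma \ref{positive}. In that case $\Vert \theta \Vert \geq 1/2D$, so $\widehat{K_H}(\theta) \ll D/H \leq N^{-1/2}$, and (3) follows again. This proves Theorem \ref{weight}, and with it Theorems \ref{main} and \ref{vdc} and Corollary \ref{ergodic}. \qed

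\part{Appendix}
\appendix

\section{Standard facts about Gowers norms}\label{app}

Let $I_1,\dots,I_r$ be finite nonempty sets, and let $\Phi, b_1,\dots,b_r$ be functions on their product, where $b_i$ is $1$-bounded and does not involve the $i$th variable. Applying the Cauchy--Schwarz inequality $r$ times (see \cite[Appendix B]{gt}) gives
\begin{equation}\label{box} \Big| \E_u \Phi(u) \prod_{i \leq r} b_i(u) \Big|^{2^r} \leq \E_{u^0,u^1} \prod_{\omega \in \{0,1\}^r} \mathcal{C}^{r - \Sigma\omega} \Phi(u^\omega), \end{equation}
where $u^\omega = (u_1^{\omega_1},\dots,u_r^{\omega_r})$. In particular the right side is nonnegative.

On a cyclic group we put $\Vert f \Vert_{U^r(\Z/N'\Z)}^{2^r} = \E_{x,h} \Delta_h f(x)$. If $f$ is supported on an interval of length less than $N'/2$, then $\sum_{x,h} \Delta_h f(x)$ is the same whether it is computed in $\Z$ or in $\Z/N'\Z$.

\begin{lemma}\label{vn}
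Let $r \geq 2$, let $f$ be supported on $[N]$, let $y \in \Z$, and let $I_1,\dots,I_r \subset \Z$ be intervals of length $O(N)$. With $b_1,\dots,b_r$ as above,
\[ \Big| \sum_{u \in I_1 \times \dots \times I_r} f(y + \Sigma u) \prod_{i \leq r} b_i(u) \Big| \ll N^r \Vert f \Vert_{U^r[N]}. \]
\end{lemma}

\begin{proof}
We may assume that $y + \Sigma u \in [N]$ for some $u$. The sum is then unchanged if we work in $\Z/N'\Z$, with $N'$ a large constant multiple of $N$. Since $r \geq 2$, each cutoff $1_{I_i}(u_i)$ can be absorbed into some $b_{i'}$ with $i' \neq i$. Now apply \eqref{box} on $(\Z/N'\Z)^r$, where the right side is $\Vert f \Vert_{U^r(\Z/N'\Z)}^{2^r}$.
\end{proof}

If $f$ is supported on $[N]$ and $F$ is arbitrary, then
\begin{equation}\label{averaging} \sum_n f(n) F(n) = N^{1-r} \sum_{u \in [-rN,N] \times [N]^{r-1}} f(\Sigma u) F(\Sigma u). \end{equation}
Taking $F(n) = e(n\theta)$ and using Lemma \ref{vn}, we get for $r \geq 2$
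\begin{equation}\label{fourier-gowers} \sup |\widehat f\,| \ll N \Vert f \Vert_{U^r[N]}. \end{equation}

For $r \geq 2$ the Gowers norms satisfy the triangle inequality, and they are unchanged when $f$ is multiplied by $e(n\theta)$. Since $\int_0^1 |\widehat{1_{[N]}}| \ll \log N$, it follows that if $f$ is supported on $[N_1]$ with $N_1 \leq 4N$, then
\begin{equation}\label{cutoff} \Vert f \Vert_{U^r[N]} \ll (\log N) \Vert f \Vert_{U^r[N_1]}. \end{equation}

Finally we state the generalised von Neumann inequality of Green and Tao, in the form given in \cite[Theorem 2.3]{gw}. Let $N'$ be prime and $s \geq 2$. Let $\psi_0,\dots,\psi_s$ be linear forms on $(\Z/N'\Z)^d$, no two of them proportional, so that the system has Cauchy--Schwarz complexity at most $s-1$. Then for $1$-bounded functions $f_i$,
\begin{equation}\label{gvn} \Big| \E_{x} \prod_{i=0}^s f_i(\psi_i(x)) \Big| \leq \min_i \Vert f_i \Vert_{U^s(\Z/N'\Z)}. \end{equation}

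\end{document}
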